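# Random graph matching above Otter's threshold in nearly linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We match two correlated Erdős–Rényi graphs of average degree $\lambda$ in time $n\lambda\,\mathrm{polylog}(n)$, for every fixed edge correlation above the square root of Otter's constant. The result covers all degrees from a large constant to $n/2$. With high probability the output contains no wrong match, and it is the whole hidden permutation down to the sharp information-theoretic threshold. The best previous running time at these correlations was $n^{2+o(1)}$, and it required $\lambda\le\mathrm{polylog}(n)$.

## 1. Introduction

Let $\pi$ be a uniformly random permutation of $[n]$. Let $A,B$ be graphs on $[n]$ such that the pairs $(A_{uv},B_{\pi(u)\pi(v)})$, $u<v$, are independent pairs of Bernoulli$(q)$ variables with correlation $\rho>0$. Assume $q\le1/2$ and put
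$$\lambda=nq,\qquad s=q+\rho(1-q),\qquad \mu=\lambda s.$$
This is the model $\mathrm{CER}(n,\lambda,s)$ of [1], and $\mu$ is the average degree of the intersection graph. The task is to recover $\pi$ from $(A,B)$. Let $\alpha\approx0.338$ be Otter's constant.

### Previous results

The following algorithms work at constant correlation.

| Reference | Correlation | Degree | Time |
|---|---|---|---|
| Mao, Rudelson, Tikhomirov [3] | close to $1$ | $(1+c)\log n\le\lambda\le n^{c'/\log\log n}$ | $n^{2+o(1)}$ |
| Mao, Wu, Xu, Yu [4] | $\rho^2>\alpha$ | $\lambda\ge\lambda_0(\rho)$ | $n^{C(\rho)}$ |
| Ding, Li [5] | any $\rho>0$ | $\lambda=n^{a+o(1)}$, $a>0$ | $n^{C(a,\rho)}$ |
| Cheng, Wang, Ying [1], extending [2] | $\rho^2>\alpha$ | $\omega(1)\le\lambda\le(\log n)^{O(1)}$ | $n^{2+o(1)}$ |

The exponent in [4] diverges as $\rho^2\downarrow\alpha$. Both [1] and [4] match $n-o(n)$ vertices without error when $\lambda\to\infty$. Both recover $\pi$ exactly when $\mu\ge(1+c)\log n$ for a constant $c>0$. Polynomial-time partial recovery at large constant degree is also obtained in [6, 7].

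Exact recovery is impossible when $\mu-\log n\to-\infty$ [8, Theorem 2]. For $\lambda=n^{o(1)}$, low-degree lower bounds suggest that no polynomial-time algorithm works at a fixed $\rho^2<\alpha$ [9].

### The new result

**Theorem 1.** There are absolute constants $C,\lambda_0$ and a randomized algorithm with the following property. Suppose that $q$ and $\rho$, which may depend on $n$, satisfy
$$\lambda\ge\lambda_0,\qquad \varepsilon:=\rho^2-\alpha\ge(\log\lambda)^{-1/3}.$$
Put $\kappa=\varepsilon^{-1}\log(2/\varepsilon)$. Given $q$, $\rho$ and the adjacency lists of $A$ and $B$, the algorithm runs in time
$$O\big(n\lambda(\log n)^{C\kappa}\big).$$
With probability $1-o(1)$, it outputs a partial matching such that:

1. no match is wrong;
2. at most $6\mu^2e^{-\mu}n$ vertices are unmatched;
3. if $\mu-\log n\to\infty$, the output equals $\pi$.

This improves the main theorem of [1] in four ways.

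- **Time.** Under the hypotheses of [1], the time falls from $n^{2+o(1)}$ to $n(\log n)^{O(1)}$. This is optimal up to the polylogarithmic factor.
- **Density.** The upper bound on $\lambda$ is removed, and a large constant $\lambda$ is allowed. For fixed $\rho^2>\alpha$ the time is nearly linear in the input size at every density.
- **Exact recovery.** The condition $\mu\ge(1+c)\log n$ becomes $\mu\ge\log n+\omega(1)$, matching the converse in [8].
- **Correlation.** The gap $\rho^2-\alpha$ may tend to zero at an explicit rate. The time is still $\lambda n^{1+o(1)}$.

To our knowledge, no subquadratic algorithm was previously known for any fixed $\rho<1$. We do not treat $\rho^2\le\alpha$, and we make no attempt to optimize constants.

### Method and credit

We build a test that decides in polylogarithmic time whether $v=\pi(u)$. One true pair can then be found with about $n$ tests. Given a true pair, $O(\lambda^2)$ tests between its two neighbourhoods reveal about $\lambda s$ further true pairs. Thus most of the $n^2$ pairs are never examined.

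The test uses signed tree counts and colour coding [10], as in [4]. Our trees have $O(\log\log n)$ edges for fixed $\rho$, whereas those in [4] have $\Theta(\log n)$. Second moments of such small trees cannot exclude all false pairs. We obtain exponential tails by truncating the counts and summing them over one further layer of independent edges. In dense graphs, that layer comes from repeatedly holding out random vertices and letting every round veto a pair.

Several ingredients have precedents. Short signatures appear in [3], inner products of neighbourhood sums in [5], and random vertex splitting in [11]. For sparse graphs we adapt the orthogonal polynomials of [7], and the amplification and dangling-tree arguments of [1, 2, 6, 7]. Restricting the number of children in the counted trees was proposed in [12]. Growing a matching from seeds is percolation matching [13]. Apart from Otter's asymptotic formula and textbook probability, everything we use is proved below.

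### Conventions

Implied constants are absolute, $\lambda_0$ is sufficiently large, and "whp" means with probability $1-o(1)$ as $n\to\infty$. As in [1], arithmetic operations have unit cost. The algorithm is halted if it exceeds its time bound, so it suffices to prove that bound whp.

No argument depends on the order in which lists are scanned. In the analysis we therefore take $\pi$ to be the identity. Write $H=A\cap B$ and $\Gamma=A\cup B$. Then $H\sim G(n,\mu/n)$ and $\Gamma\sim G(n,\nu/n)$, where $\nu=(2-s)\lambda$. Note that $s\ge\rho>0.58$.

Put $\Lambda=(\log n)^\kappa$. The hypothesis on $\varepsilon$ gives
$$\log n\le\Lambda\le\exp\big((\log n)^{1/3+o(1)}\big).\tag{1}$$

Let $|\cdot|$ be the Euclidean norm, and let $\Pi$ be the projection onto the ball of radius $\sqrt\lambda$. The map $\Pi$ is $1$-Lipschitz, and
$$|\Pi z|\le|z|,\qquad|\Pi z-z|\le\min\{|z|^2\lambda^{-1/2},\ |z|^4\lambda^{-3/2}\}.\tag{2}$$

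## 2. Three tools

### Inner products

**Lemma 2.** There is an absolute constant $C_0\ge1$ such that the following holds. Let $(\xi_i,\eta_i)$ be finitely many independent pairs of random vectors in $\mathbb R^D$, with $|\xi_i|,|\eta_i|\le1$. Suppose that $x=\sum\xi_i$ and $y=\sum\eta_i$ satisfy $\mathbb E xx^\top\preceq2I$ and $\mathbb E yy^\top\preceq2I$. For $p\ge2$, put
$$\tau=C_0p^2\sqrt D.$$

(a) If $\mathbb E\langle x,y\rangle\ge2\tau$, then $\Pr(\langle x,y\rangle<\tau)\le e^{-p}$.

(b) If $x$ and $y$ are independent, then $\Pr(\langle x,y\rangle\ge\tau)\le e^{-p}$.

*Proof.* For independent centred variables with $|X_i|\le b$, Bernstein's inequality implies
$$\Big\|\sum X_i\Big\|_p\le O(p)\Big(b+\big(\textstyle\sum\mathbb EX_i^2\big)^{1/2}\Big).$$
Let hats denote centring. For an index set $S$, put $x_S=\sum_{i\in S}\hat\xi_i$ and $y_S=\sum_{i\in S}\hat\eta_i$. Since $\operatorname{Cov}(x_S)\preceq2I$, we have $\|\langle x_S,\theta\rangle\|_p=O(p)|\theta|$ for every fixed $\theta$. Minkowski's inequality in $L^{p/2}$ then gives $\||x_S|\|_p=O(p\sqrt D)$. The same bounds hold for $y_S$.

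The vectors $x_S$ and $y_{S^c}$ are independent. Conditioning on one of them gives $\|\langle x_S,y_{S^c}\rangle\|_p=O(p^2\sqrt D)$. For a uniformly random $S$,
$$\sum_{i\ne j}\langle\hat\xi_i,\hat\eta_j\rangle=4\,\mathbb E_S\langle x_S,y_{S^c}\rangle,$$
so this sum also has $L^p$ norm $O(p^2\sqrt D)$.

The terms $\langle\hat\xi_i,\hat\eta_i\rangle$ are independent and bounded by $4$. Their second moments sum to at most $4\sum\mathbb E|\hat\xi_i|^2\le8D$. Their centred sum therefore has $L^p$ norm $O(p\sqrt D)$. Finally, $|\mathbb Ex|,|\mathbb Ey|\le\sqrt2$, so $\langle\hat x,\mathbb Ey\rangle$ and $\langle\mathbb Ex,\hat y\rangle$ have $L^p$ norm $O(p)$.

For large $C_0$, Markov's inequality now gives
$$\Pr\big(|\langle x,y\rangle-\mathbb E\langle x,y\rangle|\ge\tau/2\big)\le e^{-p}.$$
This proves (a). It also proves (b), where $|\mathbb E\langle x,y\rangle|\le2\le\tau/2$. ∎

### A family of small trees

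**Lemma 3.** Let $p\ge\log\lambda$. There are integers $k=O(\kappa)$ and $K=O(\varepsilon^{-1}\log p)$ with $2\le k\le K+1$, and a family $\mathcal T$ of $D$ pairwise non-isomorphic rooted trees, with the following properties. Each tree has $K$ edges and at most $k$ children per vertex. With $\tau=C_0p^2\sqrt D$,
$$D\rho^{K+1}\ge6\tau,\qquad Q:=2D^2(4k)^{4K}\le p^{O(\kappa)}.\tag{3}$$
The family and its rooted automorphism numbers $\operatorname{aut}T$ can be computed in time $e^{O(K)}$.

*Proof.* Otter [14] proved that the number $a_j$ of unlabelled rooted trees on $j$ vertices is asymptotic to a positive constant times $\alpha^{-j}j^{-3/2}$. Hence $a_j\ge c\alpha^{-j}j^{-3/2}$ for some $c\in(0,1]$.

Choose $k=O(\kappa)$, $k\ge2$, such that $e^{\varepsilon j/2}\ge j^{3/2}/c$ for all $j\ge k$. For $0\le\varepsilon\le1-\alpha$ we have $\rho^2/\alpha=1+\varepsilon/\alpha\ge e^{3\varepsilon/2}$. Therefore $a_k\rho^{2k}\ge e^{\varepsilon k}$.

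Let $N$ be the least multiple of $k$ with $e^{\varepsilon N/2}\ge36C_0^2p^4$, and put $K=N-1$. Since $p\ge1/\varepsilon$, we have $K=O(\varepsilon^{-1}\log p)$.

Take any sequence of $N/k$ rooted trees on $k$ vertices. Join consecutive roots, and root the result at the first root. Let $\mathcal T$ consist of the resulting isomorphism types. The resulting tree and the position of the last root determine the sequence, so $D\ge a_k^{N/k}/N$. Thus
$$D\rho^{2N}\ge e^{\varepsilon N}/N\ge e^{\varepsilon N/2}\ge36C_0^2p^4,$$
which is the first inequality in (3). The second follows from $D\le4^K$ and $\log(4k)=O(\log(2/\varepsilon))$. To construct $\mathcal T$, enumerate the sequences and compare canonical forms. ∎

### Overlap patterns

A *pattern* of rooted trees $T_1,\dots,T_j$ is a partition of the disjoint union of their vertex sets in which no block contains two vertices of the same tree. Identifying each block to a point and merging parallel edges gives its *quotient graph*. A pattern is:

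- *rooted* if all roots lie in one block;
- a *tree pattern* if it is rooted and its quotient is a tree;
- *doubled* if every quotient edge comes from at least two of the trees.

A *leaf* is a non-root vertex without children.

**Lemma 4.** For trees in $\mathcal T$, the following hold.

(a) Four trees have at most $(4K+4)^{4K+4}$ patterns.

(b) The rooted doubled patterns of $T,T'$ correspond bijectively to the rooted isomorphisms $T\to T'$.

(c) Four trees have at most $(4k)^{4K}$ tree patterns.

(d) A tree pattern is doubled if and only if no leaf of any $T_i$ forms a singleton block.

*Proof.* Part (a) bounds the number of partitions. In (b), both trees map isomorphically onto the quotient.

In a tree pattern, each $T_i$ embeds in the quotient preserving the root, and hence preserving parents. For (c), the quotient has at most $4k$ children per vertex, so it embeds in the infinite $4k$-ary tree. The four composed embeddings determine the pattern, and each has at most $(4k)^K$ possibilities.

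For (d), the edge above a block comes from exactly those trees that meet the block. If a vertex forms a singleton block, so do all its descendants. ∎

## 3. Dense graphs

Apply Lemma 3 with $p=3\log n$, and put
$$\delta=\frac1{8(K+1)},\qquad R=\lceil3\delta^{-4}\log n\rceil,\qquad L=QR\log n.$$
There is an absolute constant $C_1$ such that $L\le\Lambda^{C_1}$. Also $K\le(\log n)^{1/3+o(1)}$, so the bound in Lemma 4(a) is $n^{o(1)}$.

**Proposition 5.** If $\lambda\ge\Lambda^{C_1}$, then $\pi$ can be recovered exactly whp in time $n\lambda\Lambda^{O(1)}$.

For $u\neq v$ let $\bar A_{uv}=(A_{uv}-q)/\sqrt{nq(1-q)}$, and let $\bar A_{uu}=0$. Define $\bar B$ similarly. Off the diagonal, these entries are centred and bounded by $\lambda^{-1/2}\le1$. They have variance $1/n$, and $\mathbb E\bar A_{uv}\bar B_{uv}=\rho/n$. Independence and Cauchy–Schwarz give the following rule.

**(M)** A monomial in the entries of $\bar A,\bar B$ that involves $m$ distinct vertex pairs has expectation at most $n^{-m}$ in absolute value. The expectation is zero if some pair occurs only once.

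### 3.1 One round

Choose independent random sets $U$ in $A$ and $U'$ in $B$, each containing every vertex independently with probability $\delta$. Let $V$ and $V'$ be their complements. For $w\in V$ and $T\in\mathcal T$, define
$$F_T(w)=\frac1{\sqrt{\operatorname{aut}T}}\sum_\varphi\ \prod_{ij\in E(T)}\bar A_{\varphi(i)\varphi(j)}.\tag{4}$$
The sum is over injections from the vertices of $T$ into $V$ that send the root to $w$. Put $F(w)=(F_T(w))_{T\in\mathcal T}\in\mathbb R^D$, and put $F(w)=0$ for $w\in U$.

The algorithm approximates $F$ by colour coding. Draw $\lceil e^{K+1}L\rceil$ independent uniform colourings of $V$ with $K+1$ colours. A fixed set of $K+1$ vertices receives distinct colours with probability $\gamma=(K+1)!/(K+1)^{K+1}\ge e^{-K-1}$. Let $c_\varphi$ be $\gamma^{-1}$ times the fraction of colourings in which the image of $\varphi$ has distinct colours. Then
$$\mathbb Ec_\varphi=1,\qquad\operatorname{Var}c_\varphi\le1/L.$$
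Define $\tilde F$ by inserting the factor $c_\varphi$ in (4), and put $f(w)=\Pi\tilde F(w)$. Define $F'$ and $f'$ in the same way from $B$ and $V'$.

The held-out vertices receive the signatures
$$x_u=\sum_{w\in V}\bar A_{uw}f(w)\quad(u\in U),\qquad y_v=\sum_{w\in V'}\bar B_{vw}f'(w)\quad(v\in U').$$

**Cost.** Whp both graphs have $O(n\lambda)$ edges. The matrix $\bar A$ is a multiple of $A+qI-q\mathbf 1\mathbf 1^\top$, so multiplying it by a vector costs $O(n\lambda)$.

Fix a colouring. For a rooted tree $S$ and a set $Y$ of colours, let $g_{S,Y}(w)$ be the sum of the edge products over embeddings of $S$ in $V$ that are rooted at $w$ and use exactly the colours in $Y$, once each. Suppose that deleting an edge at the root splits $S$ into $S_1$, containing the root, and $S_2$. Then
$$g_{S,Y}(w)=\sum_{Y=Y_1\sqcup Y_2}g_{S_1,Y_1}(w)\,(\bar Ag_{S_2,Y_2})(w).$$
One tree and one colouring therefore cost $e^{O(K)}n\lambda$. The whole round costs $n\lambda\Lambda^{O(1)}$.

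Let $\mathbf f$ be the $n\times D$ matrix with rows $f(w)/\sqrt n$. Define $\mathbf f',\mathbf F,\mathbf F'$ similarly. Call the round *good* if
$$\mathbf f^\top\mathbf f\preceq2I,\qquad\mathbf f'^\top\mathbf f'\preceq2I,\qquad\rho\operatorname{tr}(\mathbf f^\top\mathbf f')\ge2\tau.$$

**Lemma 6.** A round is good with probability $1-o(1/R)$.

*Proof.* Condition on $U,U'$ with $|U\cup U'|\le3\delta n$. This inequality fails with probability $e^{-\Omega(\delta n)}$. We expand products of the sums (4) and group the tuples of injections by the pattern of their images.

*Means.* Write $(a)_j$ for the falling factorial. By (M) and Lemma 4(b),
$$\mathbb E\,\mathbf F^\top\mathbf F=\frac{(|V|)_{K+1}}{n^{K+1}}I\preceq I,\qquad\mathbb E\,\mathbf F^\top\mathbf F'=\rho^K\frac{(|V\cap V'|)_{K+1}}{n^{K+1}}I\succeq0.6\rho^KI.$$
The last step uses $(1-3\delta-K/n)^{K+1}\ge5/8-o(1)$. Similarly, $\mathbb E\,\mathbf F'^\top\mathbf F'\preceq I$.

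*Variances.* Consider an entry of $\mathbf F^\top\mathbf F$, $\mathbf F^\top\mathbf F'$ or $\mathbf F'^\top\mathbf F'$. Its variance is at most $n^{-2}$ times a sum of absolute covariances indexed by injections $\varphi_1,\dots,\varphi_4$. Here $\varphi_1,\varphi_2$ share a root, and so do $\varphi_3,\varphi_4$.

A covariance vanishes unless these two halves share an edge. In that case the quotient is connected. If it has $b$ vertices and $m$ edges, then $b\le m+1$, and by (M) its pattern contributes at most $n^{-2}\cdot n^b\cdot2n^{-m}\le2/n$. Every entry therefore has variance at most $n^{-1+o(1)}$.

By (1), $D$, $R$ and $\rho^{-K}$ are $n^{o(1)}$. Chebyshev's inequality shows that all entries lie within $n^{-1/4}$ of their means, except with probability $n^{-1/2+o(1)}$. On this event,
$$\|\mathbf F\|_{\rm op},\|\mathbf F'\|_{\rm op}\le1.1,\qquad\operatorname{tr}(\mathbf F^\top\mathbf F')\ge D\rho^K/2.\tag{5}$$

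*Approximation error.* A rooted pattern whose quotient has $b$ vertices and $m$ edges contributes at most $n^{b-1-m}$ to $\mathbb EF_T(w)^4$. This is $1$ for a tree pattern and at most $1/n$ otherwise. Lemma 4(a,c) gives $\mathbb EF_T(w)^4\le2(4k)^{4K}$, and hence $\mathbb E|F(w)|^4\le Q$.

Products over distinct edge sets are orthogonal, and $c_\varphi$ depends only on the image of $\varphi$. Hence $\mathbb E|\tilde F(w)-F(w)|^2\le D/L$. By (2) and $\lambda\ge L$,
$$\mathbb E|f(w)-F(w)|^2\le\frac{2D}L+\frac{2Q}\lambda\le\frac4{R\log n}.$$
By Markov's inequality, $\mathbf f-\mathbf F$ and $\mathbf f'-\mathbf F'$ have Frobenius norm at most $1/4$, except with probability $O(1/(R\log n))$.

Together with (5), this gives $\|\mathbf f\|_{\rm op},\|\mathbf f'\|_{\rm op}\le1.35<\sqrt2$. The trace changes by at most $\frac14(1.1+1.35)\sqrt D\le\tau$. By (3), $\rho\operatorname{tr}(\mathbf f^\top\mathbf f')\ge3\tau-\tau=2\tau$. ∎

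### 3.2 The test

Run $R$ rounds with independent random choices. A round *vetoes* $(u,v)$ if $u\in U$, $v\in U'$ and $\langle x_u,y_v\rangle<\tau$. The test accepts $(u,v)$ if no round vetoes it. One test costs $O(RD)$.

**Lemma 7.** Whp the test accepts exactly the pairs $(u,u)$.

*Proof.* Fix a round. Condition on $U$, $U'$, its colourings, and the entries of both graphs on all pairs disjoint from $U\cap U'$. This determines $f$ and $f'$. The entries between $U\cap U'$ and its complement keep their original product law.

Suppose the round is good, and let $u,v\in U\cap U'$. The summands of $x_u$ and $y_v$ have norm at most $1$ and are independent over $w$. Conditionally,
$$\mathbb Ex_ux_u^\top=\mathbf f^\top\mathbf f,\qquad\mathbb Ey_vy_v^\top=\mathbf f'^\top\mathbf f',\qquad\mathbb E\langle x_u,y_u\rangle=\rho\operatorname{tr}(\mathbf f^\top\mathbf f').$$
If $u\ne v$, then $x_u$ and $y_v$ are independent. By Lemma 2, except with probability $n^{-3}$, the round vetoes $(u,v)$ if and only if $u\ne v$. By Lemma 6 and a union bound, whp this equivalence holds in every round for all $u,v\in U\cap U'$.

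A round can veto $(u,u)$ only if $u\in U\cap U'$, so no true pair is vetoed. Except with probability $n^2(1-\delta^4)^R\le1/n$, every two distinct vertices lie together in $U\cap U'$ in some round. That round vetoes them. ∎

The algorithm cannot identify $U\cap U'$, because that set depends on $\pi$. The veto rule makes this unnecessary.

### 3.3 Proof of Proposition 5

To *expand* a matched pair $(w,w')$ means to test every pair in $N_A(w)\times N_B(w')$ and match those accepted.

Let $P$ consist of the first $\lceil10q^{-1}\log n\rceil$ vertices of $A$. This is possible because $\lambda\ge L$. Test one vertex of $P$ against all vertices of $B$, and match it. Whenever a vertex of $P$ becomes matched, expand its pair once.

Since $|P|qs\ge5\log n$, whp $H[P]$ is connected and every other vertex has an $H$-neighbour in $P$. By Lemma 7, every vertex is then matched correctly. Whp all degrees in $A$ and $B$ are at most $2\lambda$, so the number of tests is at most $n+4\lambda^2|P|=O(n\lambda\log n)$. ∎

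## 4. A test for Galton–Watson trees

From now on assume $\lambda<\Lambda^{C_1}$, and apply Lemma 3 with $p=3\log\lambda$. Then
$$\log Q=O\big((\log\lambda)^{1/3}(\log\log\lambda)^2\big).$$
Since $\lambda_0$ is large,
$$Q\le\lambda/100.\tag{6}$$
In particular, $D$, $K$ and $2^k$ are at most $\lambda$.

Take a Galton–Watson tree with Poisson$(\nu)$ offspring. Independently mark each edge "both", "$A$ only" or "$B$ only", with probabilities proportional to $s$, $1-s$ and $1-s$. Let $t$ and $t'$ be the root components of the $A$-edges and of the $B$-edges. Each is a Poisson$(\lambda)$ Galton–Watson tree. Write $\mathbb P$ for their joint law and $\mathbb Q$ for the product of their marginals. For a vertex $c$, let $t_c$ be the subtree rooted at $c$.

### 4.1 Signed counts

Let $\operatorname{inj}(T,t)$ be the number of root-preserving injective homomorphisms from $T$ to $t$. Define
$$G_T(t)=\sum_{J\subseteq\operatorname{leaves}(T)}(-\lambda)^{|J|}\operatorname{inj}(T-J,t).$$
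For $T\in\mathcal T$, put $F_T=G_T/\sqrt{\lambda^K\operatorname{aut}T}$, and let $F=(F_T)_{T\in\mathcal T}$.

**Lemma 8.** Under $\mathbb P$,
$$\mathbb EF(t)=0,\quad\mathbb EF(t)F(t)^\top=I,\quad\mathbb E\langle F(t),F(t')\rangle=Ds^K,\quad\mathbb E|F(t)|^4\le Q.$$

*Proof.* Let each $t^{(i)}$ be $t$ or $t'$. A tuple of embeddings $T_i\to t^{(i)}$ is the same as a tree pattern together with an embedding of its quotient into the marked tree that respects the required marks. The factorial moments of the Poisson law give
$$\mathbb E\prod_i\operatorname{inj}(T_i,t^{(i)})=\sum_{\text{tree patterns }\sigma}\operatorname{wt}(\sigma).$$
Here $\operatorname{wt}(\sigma)$ is a product over the quotient edges. An edge contributes $\lambda s$ if it is required in both $t$ and $t'$, and $\lambda$ otherwise.

Fix sets of leaves $J_i$. Deleting them is a bijection from the tree patterns of $(T_i)$ in which these leaves are singleton blocks to the tree patterns of $(T_i-J_i)$. It divides the weight by $\lambda^{\sum|J_i|}$. Thus the coefficient of $\operatorname{wt}(\sigma)$ in $\mathbb E\prod_iG_{T_i}(t^{(i)})$ is $\sum_J(-1)^{|J|}$, where $J$ ranges over all sets of singleton leaves of $\sigma$. By Lemma 4(d),
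$$\mathbb E\prod_iG_{T_i}(t^{(i)})=\sum_{\text{doubled tree patterns }\sigma}\operatorname{wt}(\sigma).$$

For one tree this sum is empty. For two trees, apply Lemma 4(b). For four trees, a doubled quotient has at most $2K$ edges, so Lemma 4(c) gives $\mathbb EF_T^4\le(4k)^{4K}$. ∎

Put $f=\Pi F$ and $x(t)=\lambda^{-1/2}\sum_cf(t_c)$, where $c$ ranges over the children of the root. The test $\Psi_0$ accepts $(t,t')$ if $\langle x(t),x(t')\rangle\ge\tau$. It depends only on the first $K+1$ generations below the roots.

**Lemma 9.** $\mathbb P(\Psi_0\text{ rejects})\le\lambda^{-3}$ and $\mathbb Q(\Psi_0\text{ accepts})\le\lambda^{-3}$.

*Proof.* By (2), (6) and Lemma 8,
$$\mathbb E|f-F|^2\le0.01,\qquad\sqrt\lambda\,|\mathbb Ef|\le0.01.$$

Replace the Poisson offspring of the root by $N$ independent slots. In the correlated case, a slot holds a common child with probability $\lambda s/N$, and each kind of exclusive child with probability $\lambda(1-s)/N$. In the independent case, use independent slots for the two trees, each occupied with probability $\lambda/N$. As $N\to\infty$, these laws converge in total variation to $\mathbb P$ and $\mathbb Q$.

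Each slot contributes vectors of norm at most $1$. For a unit vector $\theta$,
$$\mathbb E\langle x(t),\theta\rangle^2\le\mathbb E\langle f,\theta\rangle^2+\lambda|\mathbb Ef|^2\le1.1^2+0.01^2<2.$$
In the correlated case, Cauchy–Schwarz, $s\ge\rho$ and (3) give
$$\mathbb E\langle x(t),x(t')\rangle=s\,\mathbb E_{\mathbb P}\langle f(t),f(t')\rangle+\Big(1-\frac1N\Big)\lambda|\mathbb Ef|^2\ge Ds^{K+1}-0.2\sqrt D\ge2\tau.$$
Apply Lemma 2 and let $N\to\infty$. ∎

### 4.2 Amplification

Let $r=\lceil\lambda/4\rceil$. The test $\Psi_{j+1}$ accepts $(t,t')$ if both roots have at most $2\lambda$ children, and there are distinct children $a_1,\dots,a_r$ of the root of $t$ and distinct children $b_1,\dots,b_r$ of the root of $t'$ such that $\Psi_j$ accepts every pair $(t_{a_i},t'_{b_i})$.

**Lemma 10.** For all $j\ge0$,
$$\mathbb P(\Psi_j\text{ accepts})\ge0.99,\qquad\beta_j:=\mathbb Q(\Psi_j\text{ accepts})\le\lambda^{-3(\lambda/12)^j}.$$

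*Proof.* The case $j=0$ is Lemma 9. Assume both claims for $j$.

Under $\mathbb P$, the number of common children whose subtrees are accepted by $\Psi_j$ is Poisson with mean at least $0.99s\lambda\ge\lambda/2$. With probability $1-e^{-\Omega(\lambda)}\ge0.99$, this number is at least $r$ and both roots have at most $2\lambda$ children.

Under $\mathbb Q$, the expected number of pairs of ordered $r$-tuples of distinct children is $\lambda^{2r}$. Since $\beta_j\le\lambda^{-3}$, we obtain $\beta_{j+1}\le(\lambda^2\beta_j)^r\le\beta_j^{r/3}$. ∎

Let $h$ be the least integer with $(\lambda/12)^h\ge\log n$. Since $2\lambda\le(\lambda/12)^2$,
$$\beta_h\le n^{-5},\qquad(2\lambda)^h\le(\lambda\log n)^2.\tag{7}$$
The test $\Psi_h$ depends on $d:=h+K+1$ generations. Both $d$ and $\log\lambda$ are at most $(\log n)^{1/3+o(1)}$, so
$$(\lambda\log n)^{O(d)}=n^{o(1)}.\tag{8}$$

## 5. Sparse graphs

### 5.1 Local structure

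Whp $\Gamma$ has the following properties.

**(G1)** Its maximum degree is at most $\lambda\log n$. By (8), every ball of radius $d+1$ then has at most $n^{1/4}$ vertices.

**(G2)** No subgraph on at most $6d+8$ vertices has more edges than vertices.

The first is a Chernoff bound. For the second, the expected number of subgraphs with $j\le6d+8$ vertices and $j+1$ edges is at most $\sum_jn^j(j^2\nu/n)^{j+1}=n^{-1+o(1)}$, by (8).

Balls are understood as induced subgraphs. Call a tree *small* if it has at most $n^{1/4}$ vertices.

**Lemma 11.** Let $\Gamma'$ be $\Gamma$, or $\Gamma$ with two fixed vertices removed. Fix distinct vertices $a,b$ of $\Gamma'$ and $\ell\in\{d,d+1\}$. Let $\mathcal E$ be any property of pairs of unlabelled marked rooted trees.

The probability that the radius-$\ell$ balls around $a$ and $b$ in $\Gamma'$ are disjoint small trees satisfying $\mathcal E$ is $1+o(1)$ times the probability that two independent marked Galton–Watson trees, cut at depth $\ell$, are small and satisfy $\mathcal E$. The $o(1)$ is uniform in $\mathcal E$.

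*Proof.* Fix small unmarked rooted trees $S_1,S_2$ of height at most $\ell$. Suppose they have in total $m$ edges and $i$ vertices of depth less than $\ell$. They can be placed disjointly at $a,b$ in $(1+o(1))n^m/(\operatorname{aut}S_1\operatorname{aut}S_2)$ ways. A placement equals the pair of balls exactly when its $m$ edges are present and a specified set of $in+O(\sqrt n)$ other pairs is absent. The total probability is therefore
$$(1+o(1))\frac{\nu^me^{-\nu i}}{\operatorname{aut}S_1\operatorname{aut}S_2}.$$
The fraction is exactly the Galton–Watson probability of $(S_1,S_2)$. Given the unmarked trees, the marks have the same law in both models. Sum over $S_1,S_2$. ∎

### 5.2 The test

Let $A\langle u\rangle$ be the tree of non-backtracking walks in $A$ that start at $u$. Let $A\langle u\to a\rangle$ be its subtree at the child $a$. Use the same notation for $B$. The graph test accepts $(u,v)$ if $\Psi_{h+1}$ accepts $(A\langle u\rangle,B\langle v\rangle)$.

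**Cost.** These trees are never constructed. The subtree below a walk depends only on its last directed edge. Moreover,
$$G_T(t)=\sum_J(-\lambda)^{|J|}\sum_\varphi\prod_{c\notin J}G_{T_c}(t_{\varphi(c)}).$$
Here $c$ ranges over the children of the root of $T$, and $J$ ranges over sets of those children that are leaves. The map $\varphi$ ranges over injections of the remaining children into the children of the root of $t$. For a one-vertex tree, $G_T=1$.

To evaluate this sum, process the children of the root of $t$ one at a time, recording which subset of the at most $k$ children in $T$ has been used. This takes $O(k2^k)$ operations per child. Do so for every directed edge and every subtree $T_c$ of a tree in $\mathcal T$, including the whole tree, in order of increasing size. By (6) and (G1), all vectors $x(A\langle u\to a\rangle)$ and $x(B\langle v\to b\rangle)$ are computed in time $n(\lambda\log n)^{O(1)}$.

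One graph test then makes $O((2\lambda)^{2h+2})$ recursive calls. Each call computes an inner product or a maximum bipartite matching on $O(\lambda)$ vertices. By (7), one test costs $(\lambda\log n)^{O(1)}$.

**Lemma 12.** Whp the test rejects every pair $(u,v)$ with $u\ne v$, and the set $W=\{u:(u,u)\text{ is accepted}\}$ has at least $0.9n$ elements.

*Proof.* We begin with true pairs. By (8) and Markov's inequality, the marked Galton–Watson tree cut at depth $d+1$ is small whp. Apply Lemma 11 with $\ell=d+1$, and Lemma 10. For distinct $a,b$, the indicators of $a\in W$ and $b\in W$ are within $o(1)$ in total variation of two independent Bernoulli variables with a common mean of at least $0.99$. Chebyshev's inequality gives $|W|\ge0.9n$ whp.

For false pairs, call distinct vertices $(u,v,a,b)$ *bad* if both of the following hold:

- the radius-$d$ balls around $a$ and $b$ in $\Gamma-\{u,v\}$ are disjoint small trees;
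- $\Psi_h$ accepts the $A$-component of the first root together with the $B$-component of the second root.

By Lemma 11 and (7), a bad quadruple exists with probability $O(n^4\cdot n^{-5})$. Assume that there is none, and that (G1) and (G2) hold.

Fix $u\ne v$. Consider the subgraph of $\Gamma$ induced by the vertices within distance $d+1$ of $\{u,v\}$. Take a breadth-first forest of it with roots $u$ and $v$. At most two edges of this subgraph lie outside the forest. Indeed, three such edges, together with $u$, $v$ and the forest paths from their endpoints to the roots, would violate (G2).

Call a directed edge from $u$ or $v$ to a neighbour $c$ *clean* if it is a forest edge and the branch rooted at $c$ contains no endpoint of a non-forest edge. Each end of a non-forest edge spoils at most one such directed edge. Hence at most four are not clean.

For a clean edge, the branch at $c$ is the radius-$d$ ball around $c$ in $\Gamma-\{u,v\}$. It also agrees, to depth $d$, with the tree of non-backtracking continuations of that edge. Branches of different clean edges are disjoint.

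Suppose $(u,v)$ is accepted. Then $\Psi_h$ accepts $r\ge5$ pairs $(A\langle u\to a_i\rangle,B\langle v\to b_i\rangle)$, and the $2r$ directed edges involved are distinct. For some $i$ both edges are clean. Then $(u,v,a_i,b_i)$ is bad, a contradiction. ∎

### 5.3 The algorithm

A *witness* for $(u,v)$ is a matched pair $(w,w')$ with $uw\in A$ and $vw'\in B$.

1. Choose $\lceil\log n\rceil$ uniformly random vertices of $A$. Test each against all vertices of $B$, and match the accepted pairs. Expand every matched pair once, as in Section 3.3, until no new pair appears.
2. While some pair of unmatched vertices has at least three witnesses, match it.
3. If $\mu\ge\log n$, simultaneously match all pairs of unmatched vertices that have a witness.

By (G1), Step 1 makes $O(n(\lambda\log n)^2)$ tests. For Steps 2 and 3, keep the nonzero witness counts in a balanced search tree, and queue a pair when its count reaches three. Each new match changes at most $(\lambda\log n)^2$ counts. The total time is
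$$n(\lambda\log n)^{O(1)}\le n\Lambda^{O(1)}.$$

**Step 1 matches at least half the vertices.** By Lemma 12, this step makes no error. It matches every component of $H[W]$ that contains a sampled vertex.

Suppose all components of $H[W]$ have fewer than $n/2$ vertices. Then some union of components has between $0.2n$ and $0.5n$ vertices. It has no $H$-edge to the rest of $W$, which has at least $0.4n$ vertices. The probability that $H$ contains any two such sets is at most $3^ne^{-0.08\mu n}=o(1)$. So whp $H[W]$ has a component of size at least $n/2$, and whp the sample meets it.

**Step 2 leaves few vertices unmatched.** A first wrong match would give a copy of $K_{2,3}$ in $\Gamma$, contradicting (G2). Let $Z$ be the unmatched set after Step 2. Then $|Z|\le n/2$, and
$$\text{every vertex of }Z\text{ has at most two }H\text{-neighbours outside }Z.\tag{9}$$

For a fixed set of size $z=\zeta n$, the conditions in (9) are independent over its vertices. Each has probability
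$$\Pr\big(\operatorname{Bin}(n-z,\mu/n)\le2\big)\le\mu^2e^{-\mu(1-\zeta)}.$$
The expected number of sets of size $z$ satisfying (9) is therefore at most $g(\zeta)^z$, where
$$g(\zeta)=e\mu^2e^{-\mu(1-\zeta)}/\zeta.$$
Put $\zeta_0=6\mu^2e^{-\mu}$. Since $\mu$ is large, $g(\zeta_0)=e^{1+\mu\zeta_0}/6\le1/2$ and $g(1/2)\le1/2$. The function $g$ is log-convex, so $g\le1/2$ on $[\zeta_0,1/2]$. Summing $2^{-z}$ shows that whp
$$|Z|\le\max\{6\mu^2e^{-\mu}n,\ 6\log^2n\}.\tag{10}$$
If $\mu<\log n$, the maximum is the first term, and Theorem 1 follows in this case.

**Step 3 matches every non-isolated vertex.** Let $\mu\ge\log n$. Now (10) gives $|Z|\le6\log^2n$. Call a vertex *low* if its $H$-degree is at most $6$. Two further properties hold whp.

- No two low vertices are within distance $2$ in $\Gamma$. The expected number of such pairs is at most
$$O(n\lambda^2)\Pr\big(\operatorname{Bin}(n-3,\mu/n)\le6\big)^2\le n^{1+o(1)}e^{-2\mu}=o(1).$$
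- No nonempty set of $j\le6\log^2n$ vertices spans at least $2j$ edges of $H$. The expected number of such sets is at most $\sum_j(j^4\mu^2/n)^j=o(1)$.

Let $Z'$ be the set of vertices in $Z$ that are not low. A vertex of $Z'$ has at least seven $H$-neighbours. At most two lie outside $Z$, by (9), and at most one is low. Hence at least four lie in $Z'$. The second property forces $Z'=\varnothing$, so every vertex of $Z$ is low.

By the first property, distinct vertices of $Z$ have no common neighbour in $\Gamma$. Step 3 therefore makes no error. Every $H$-neighbour of a vertex $u\in Z$ lies outside $Z$, and so gives a witness for $(u,u)$. Only isolated vertices of $H$ can remain unmatched.

The expected number of isolated vertices is at most $2ne^{-\mu}$. By Markov's inequality, whp there are at most $6\mu^2e^{-\mu}n$ of them. If $\mu-\log n\to\infty$, whp there are none.

This proves Theorem 1 for $\lambda<\Lambda^{C_1}$. Proposition 5 covers all remaining $\lambda$. ∎
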